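\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\p}{{\em Proof}. }
\newcommand{\qed}{~$\Box$\medskip}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cU}{{\cal U}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\tn}{|\!|\!|}
\newcommand{\ov}{\overline}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\lc}{\operatorname{lc}}

\title{Smoothness of the diffusion matrix for lattice gases with mixing Gibbs measures}
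\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For a lattice gas on $\Z^d$, $d\geq2$, with any finite range interaction and any positive reversible jump rates, the bulk diffusion matrix is shown to be a $C^\infty$ function of the density and of the interaction wherever the Gibbs measure is strongly mixing, the densities $0$ and $1$ included. Smoothness in the density was known for product measures, and one continuous derivative for Gibbs measures. The proof adapts a commutator method from the Hodge theory of Riemannian foliations.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

A {\em lattice gas} with Kawasaki dynamics consists of particles on $\Z^d$, at most one per site, which jump to empty neighboring sites with rates that are reversible for a Gibbs measure. On large scales its density is governed by an equation
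$$\pa_t\rho=\operatorname{div}\big(D(\rho)\operatorname{grad}\rho\big)\;.$$
Unless the rates satisfy the very special gradient condition, the {\em diffusion matrix} $D$ is given only by a variational problem in infinitely many variables, for an operator without spectral gap. This paper is about the regularity of $D$.

A function of $\eta\in\{0,1\}^{\Z^d}$ is {\em local} if it depends on finitely many coordinates. Let $\tau_x$ be the translation by $x$, and write $\bar f$ for the formal sum $\sum_x\tau_xf$. The Hamiltonian is $H=\bar h$ with $h$ local, and $N=\sum_x\eta_x$ is the number of particles. Let $\pi_{xy}$ act on functions by exchanging $\eta_x$ and $\eta_y$, and set
$$T_{xy}=\pi_{xy}-1\;,\quad T_i=T_{0e_i}\;.$$
The rates are strictly positive local functions $c_1,\dots,c_d$ with $\pi_{0e_i}c_i=c_i\exp(T_iH)$, and the generator is
$$L=\sum_{x,i}(\tau_xc_i)\,T_{x,x+e_i}\;.$$
We let $h$ and the $c_i$ depend smoothly, with fixed supports, on a parameter $\beta$ in an open subset of some Euclidean space; for instance, $\beta$ may be the inverse temperature.

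For $p\in[0,1]$, consider the Gibbs specification with Hamiltonian $H$ whose a priori measure is the Bernoulli measure of density $p$. Its chemical potential is $\lambda=\log(p/(1-p))$. Let $E_\Lambda$ be the Gibbs average over the variables in a finite set $\Lambda$, the other ones being frozen, and let $Q_x=1-E_{\{x\}}$. Given an integer $r$ larger than the diameter of the support of $h$, set $\Lambda_\ell=[-r\ell,r\ell)^d\cap\Z^d$ and $E_\ell=E_{\Lambda_\ell}$; thus $E_0=1$.

We say that $(\beta,p)$ is a {\em mixing point} if there are $r$ and $C$ such that the following holds in a neighborhood of $(\beta,p)$, for all $\ell\geq1$:
\begin{itemize}
\item[(M1)] $\osc E_\ell u\leq C\ell^Ce^{-(\ell-k)/C}\|u\|_\infty$ if $u$ depends only on the variables in $\Lambda_k$, $k\leq\ell$.
\item[(M2)] $E_\ell(u-E_\ell u)^2\leq C\ell^C\sum_{x\in\Lambda_\ell}E_\ell(Q_xu)^2$ for all local $u$.
\end{itemize}
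Both properties follow from the usual strong mixing condition for large cubes, and in particular from Dobrushin's uniqueness condition \cite{SZ}, \cite{LY}, \cite{Ma}. Let $\cU$ be the set of mixing points. On $\cU$ there is a unique Gibbs measure $\mu$. Its density and compressibility are $\rho=\mu(\eta_0)$ and $\chi=\sum_x\Cov(\eta_0,\eta_x)$.

Set $\nabla_i=(c_i/2)^{1/2}T_i$. The elements of $L^2(\mu)^d$ will be called {\em forms}. For local $f$, the sum $\nabla\bar f=\sum_x\nabla\tau_xf$ has finitely many nonzero terms, and such forms are called {\em exact}. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of the exact forms. Then $D$ is the symmetric matrix defined by
\begin{equation}\label{e:D}
\chi\;\xi\cdot D\xi=\inf_{f\ \rm local}\|g^\xi+\nabla\bar f\|^2=\|\Pi g^\xi\|^2\;,\quad
g^\xi_i=(c_i/2)^{1/2}\xi_i\,(\eta_0-\eta_{e_i})\;,
\end{equation}
for $\xi\in\R^d$; see \cite{Sp}, \cite{VY}. Our general result, proved in Section~\ref{sec:general}, says that $\Pi$ is regular both in the configuration and in the parameters.

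\begin{thm}\label{t:general}
Suppose $d\geq2$, and let $g$ be a form whose components are local functions depending smoothly on $\beta$, with fixed supports. Then:
\begin{itemize}
\item[$($i$)$] At each point of $\cU$ with $0<p<1$, the components of $\Pi g$ are in the domain of every power of the heat bath generator $\sum_xQ_x$.
\item[$($ii$)$] $\|\Pi g\|^2$ is a $C^\infty$ function on $\cU$, up to $p=0$ and $p=1$.
\end{itemize}
\end{thm}

In Section~\ref{sec:D} we apply it to the forms $g^\xi$ and obtain the following.

\begin{thm}\label{t:D}
Suppose $d\geq2$. Then $(\beta,\rho)$ are smooth local coordinates on $\cU$, and $D$ is a $C^\infty$ function of them, up to $\rho=0$ and $\rho=1$. In particular, if a lattice gas is mixing for all $p\in[0,1]$, then $D\in C^\infty([0,1])$.
\end{thm}

The question of the regularity of $D$ goes back to the derivations of the hydrodynamic equation by T.~Funaki, K.~Uchiyama and H.-T.~Yau \cite{FUY} for $H=0$, and by S.~R.~S.~Varadhan and H.-T.~Yau \cite{VY} for mixing Gibbs measures. The relative entropy method used in \cite{FUY} requires classical solutions, whereas the variational formula was only shown to define a continuous function.

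For $H=0$, C.~Bernardin \cite{Be} proved that $D$ is smooth, using the method introduced by C.~Landim, S.~Olla and S.~R.~S.~Varadhan \cite{LOV} for the self-diffusion coefficient. A.~Giunti, C.~Gu, J.-C.~Mourrat and M.~Nitzschner \cite{GGMN} proved the analogous result for Poisson measures. Independence is used in an essential way in these works. For mixing Gibbs measures, the best result we know of is that of Y.~Nagahata \cite{Na}, who obtained one continuous derivative in the density. For $d\geq2$, Theorem~\ref{t:D} gives all derivatives, also with respect to the temperature. The case $d=1$ is not covered by our proof (Remark~\ref{rem:d=1}).

Mixing is needed only near the point under consideration. So Theorem~\ref{t:D} also applies to systems with a phase transition.

\begin{cor}\label{c:dilute}
Suppose $d\geq2$. For every finite range interaction and at every temperature, $D$ is a $C^\infty$ function of $\rho$ on $[0,\delta)\cup(1-\delta,1]$ for some $\delta>0$. In particular it has an asymptotic expansion to all orders in powers of the density.
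\end{cor}

\begin{cor}\label{c:Ising}
For the nearest neighbor ferromagnetic Ising lattice gas on $\Z^2$, with any rates as above, $D$ is a $C^\infty$ function of temperature and chemical potential outside the closed coexistence line.
\end{cor}

The idea of the proof comes from the work of J.~A.~\'Alvarez L\'opez and Yu.~A.~Kordyukov \cite{AK} on Riemannian foliations. They showed that the projection onto leafwise harmonic forms preserves smoothness, even if the leafwise Laplacian has no spectral gap. Their tool is a transversely elliptic operator whose commutator with the leafwise differential can be expressed through that differential; this makes all estimates uniform as the spectral parameter tends to zero.

Here the leaves are the classes of configurations connected by finitely many jumps, $\nabla$ is the leafwise differential, and one moves transversely by creating or destroying particles. If $H=0$, then $\sum_xQ_x$ commutes with all exchanges. For an interacting gas, its commutator with $\nabla$ does not in general annihilate even $N$, so it cannot be estimated by $\nabla$. We construct another symmetric operator $A$, which dominates $\sum_xQ_x$, such that $[A,\nabla]$ annihilates $1$, $N$ and $N^2$. Modulo leafwise derivatives, this commutator only detects three neighboring flips. The relative motion of three particles is transient when $d\geq2$, and this yields an inequality of Hardy type which replaces the commutator identity of \cite{AK}. The variation of $\mu$ is then expressed by further operators with the same property.

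Some other ingredients have known antecedents. Estimates weighted by the degree of a polynomial, which is what $\sum_xQ_x$ measures when $H=0$, are the basis of \cite{LOV} and \cite{Be}. The relation between transience and vanishing to finite order in the density appears in \cite{SX}. Our algebra of operators and the transport of $\mu$ are modelled on the theory of gapped quantum spin systems \cite{HW}, \cite{BMNS}, \cite{KS}. Lemma~\ref{l:jump} is a moving particle lemma of the kind used in \cite{VY}, and the grouping of sites in its proof follows \cite{QY}.

The following conventions are used below. The parameters vary in a compact box contained in $\cU$ on which (M1) and (M2) hold with fixed $r$ and $C$. Constants are independent of the point of this box, and of the number $\e$ introduced later. Objects are called {\em bounded} when each of their norms is bounded by such a constant. A family indexed by $\ell$ or $x$ is {\em rapidly decreasing} when each of its norms decreases faster than any power. We write $\la\ ,\ \ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$, and $\|\cdot\|$ also for the operator norm. The letter $b$ denotes a nearest neighbor bond, and $\kappa=\sqrt{p(1-p)}$.

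\section{Quasi-local operators}\label{sec:operators}

This section sets up the algebra in which all commutators will be computed. Let $\cB$ be the Fr\'echet space of functions whose uniform distance to the functions of the variables in $\Lambda_\ell$ is rapidly decreasing. Put
$$\lla u,v\rra=\sum_x\Cov(u,\tau_xv)\;,\quad \tn u\tn^2=\lla u,u\rra\;.$$

\begin{lem}\label{l:static}
For $u,v\in\cB$, the functions $\mu(u)$ and $\lla u,v\rra$ are smooth in $(\beta,p)$, their derivatives are continuous in $u$ and $v$, and the series defining $\lla u,v\rra$ can be differentiated term by term. Along a curve of parameters with $0<p<1$, and for local $u$,
\begin{equation}\label{e:response}
\frac d{dt}\mu_t(u)=\sum_x\Cov_t\big(u,\tau_x(\lambda'\eta_0-h')\big)\;.
\end{equation}
Moreover $\chi=\pa_\lambda\rho=\kappa^2\pa_p\rho$ and $\pa_p\rho\geq1/C$.
\end{lem}

\p The derivative of $E_\ell u$ with respect to one parameter is a sum of $O(\ell^d)$ terms $E_\ell(ku)-E_\ell(k1)E_\ell u$. For a component of $\beta$, the operator $k$ is multiplication by a local function. For $p$, it is the difference operator in one variable conjugated by $e^{H}$. These operators and their derivatives are bounded for the uniform norm. So the derivatives of order $j$ of $E_\ell u$ are $O(\ell^{dj}\|u\|_\infty)$.

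By (M1), $E_{\ell+1}u-E_\ell u$ is rapidly decreasing, uniformly in the parameters. By interpolation, so are its derivatives. This proves the assertions about $\mu(u)$. In the same way, $\Cov(u,\tau_xv)$ is rapidly decreasing by (M1), and its derivatives grow at most polynomially in $x$; hence they are rapidly decreasing.

Formula (\ref{e:response}) follows from its version in $\Lambda_\ell$ by dominated convergence, using (M1), and it gives $\chi=\pa_\lambda\rho$. Finally, the variables at the sites of $r\Z^d$ are independent given the other ones, with conditional variances at least $\kappa^2/C$. Thus the variance of the number of particles in a large cube is at least $\kappa^2/C$ times its volume, and $\chi\geq\kappa^2/C$.\qed

From now on we fix a point with $0<p<1$. An operator is {\em supported} in a finite set $\Lambda$ if it is the tensor product of an endomorphism of the functions on $\{0,1\}^\Lambda$ with the identity. Such operators are called local. They are continuous on $L^2(\mu)$, and their adjoints are supported in the $r$-neighborhood of $\Lambda$. If the cardinality of $\Lambda$ is bounded, their norms with respect to $\mu$ and to the Bernoulli measure are uniformly comparable. In particular the operators $\pi_{xy}$ have uniformly bounded norm, and so do the operators
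$$\pa_xu=\kappa\,\big(u|_{\eta_x=1}-u|_{\eta_x=0}\big)\;.$$
The $\pa_x$ commute and $\pa_x^2=0$. The norms $\|\pa_xu\|$ and $\|Q_xu\|$ are uniformly comparable, and
\begin{equation}\label{e:Q}
Q_x=\big(\kappa^{-1}(Q_x\eta_x)\,E_{\{x\}}\big)\,\pa_x\;,
\end{equation}
where the first factor has bounded norm. If $|x-y|_\infty\geq r$, then the orthogonal projections $Q_x$ and $Q_y$ commute, and $\|Q_xQ_yu\|$ is comparable to $\|\pa_x\pa_yu\|$. We set
$$\pa^{(0)}=1\;,\quad \pa^{(k)}=\pa_0\,\pa_{e_1}\cdots\pa_{(k-1)e_1}\;.$$

Let $\delta_\ell(B)$ be the distance in norm from an operator $B$ to those supported in $\Lambda_\ell$. Let $\cA$ be the Fr\'echet $*$-algebra of operators for which all the norms
$$|B|_m=\|B\|+\sup_\ell\ell^m\delta_\ell(B)$$
are finite. Since $|B|_m^2\leq4\|B\|\,|B|_{2m}$, a family with polynomial growth in $\cA$ is rapidly decreasing in $\cA$ as soon as it is so in operator norm.

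Let $\cS=\cA1\subset L^2(\mu)$, with the quotient norms. It contains $\cB$ continuously, and local functions are dense in it. Let $\cI_0=\{B\in\cA:B1=0\}$.

For $X\in\cA$, write $X_x=\tau_xX\tau_{-x}$, and let $\bar X$ be the formal sum $\sum_xX_x$. The commutators $[X_x,B]$ are rapidly decreasing, so $B\mapsto[\bar X,B]$ is a continuous derivation of $\cA$. If $X\in\cI_0$ and $f=F1\in\cS$, then the series
$$\bar Xf=\sum_xX_xf=[\bar X,F]1\;,\quad X\bar f=\sum_xX\tau_xf=[X,\bar F]1$$
converge in $\cS$ and depend continuously on $f$.

\begin{lem}\label{l:basic}
We have the following properties, with bounded results for bounded data:
\begin{itemize}
\item[$($i$)$] $\Cov(u,\tau_xv)$ is rapidly decreasing for $u,v\in\cS$. So $\lla\ ,\ \rra$ extends continuously to $\cS$.
\item[$($ii$)$] If $u\in\cS$ and $\mu(u)=0$, there is $\Gamma_u\in\cA$ with $\Gamma_u1=u$ and $\Gamma_u^*1=0$.
\item[$($iii$)$] Each $B\in\cI_0$ is equal to $\sum_xK(x)\pa_x$, where $K(x)$ is rapidly decreasing in $\cA$ and depends linearly and continuously on $B$. Each $K(x)$ is in the closure of $B\cA$.
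\end{itemize}
\end{lem}

\p Suppose first that $B$ is supported in $\Lambda_k$. Then $BE_\ell=(B1)E_\ell$ for $\ell\geq k$. The function $E_kB1$ depends only on the variables in $\Lambda_{k+1}$, and its uniform norm is $\|E_kBE_k\|\leq\|B\|$. Apply (M1) to this function, and approximate a general $B\in\cA$ by an operator supported in $\Lambda_{[\ell/2]}$. We get that
\begin{equation}\label{e:EBE}
E_\ell BE_\ell-\mu(B1)E_\ell\quad\mbox{is rapidly decreasing.}
\end{equation}
The same approximation shows that $BE_\ell$ is rapidly decreasing when $B1=0$. Indeed $\|BE_\ell\|^2=\|E_\ell B^*BE_\ell\|$, and (\ref{e:EBE}) applies to $B^*B$.

If $v=F1$ and $\ell$ is a small multiple of $|x|$, then $F_x$ commutes with $E_\ell$ up to a rapidly decreasing error. So $\la u,\tau_xv\ra$ can be replaced by $\la E_\ell u,\tau_xv\ra$, and (i) follows from (\ref{e:EBE}).

Let $\Delta_\ell=E_\ell-E_{\ell+1}$. If $u=B1$ has mean zero, then the series $\Gamma_u=\sum_{\ell\geq0}\Delta_\ell BE_{\ell+1}$ converges in $\cA$ by (\ref{e:EBE}), and it satisfies (ii).

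By (M2) we have $1-E_\ell=G_\ell\sum_{x\in\Lambda_\ell}Q_x$, with $G_\ell$ supported in $\Lambda_{\ell+1}$ and $\|G_\ell\|\leq C\ell^C$. Hence, for $B\in\cI_0$,
$$B=\sum_{\ell\geq0}B\Delta_\ell=\sum_{\ell\geq0}\ \sum_{x\in\Lambda_{\ell+1}}B\Delta_\ell G_{\ell+1}Q_x\;,$$
and (iii) follows from (\ref{e:Q}).\qed

Next we measure how far an operator is from annihilating the functions of $N$. For $B\in\cA$ define the formal series
$$B^z=e^{-zN}Be^{zN}=B+z[B,N]+\frac{z^2}2[[B,N],N]+\cdots\in\cA[[z]]\;.$$
We have $(BB')^z=B^zB'^z$. So
$$\cI_k=\{B\in\cA: B^z1=O(z^{k+1})\}\;,\quad k\geq-1\;,$$
is a closed left ideal, invariant by translations; here $\cI_{-1}=\cA$. Every $T_{xy}$ belongs to all these ideals, and
$$(\pa^{(k)})^z1=(\kappa z)^k+O(z^{k+1})\;.$$
For $B\in\cI_{k-1}$, define its leading coefficient $\lc_kB\in\cS$ by
$$B^z1=(\kappa z)^k\lc_kB+O(z^{k+1})\;.$$

\begin{lem}\label{l:structure}
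Let $0\leq k\leq3$. Each $B\in\cI_{k-1}$ can be written as
$$B=K\pa^{(k)}+\sum_{x,y}K(x,y)\,T_{xy}\;,$$
with $K\in\cA$ and $K(x,y)$ rapidly decreasing in $\cA$. These operators depend linearly and continuously on $B$, with uniform bounds. In particular $\lc_kB=K1$ is bounded if $B$ is bounded.
\end{lem}

\p The case $k=0$ is trivial. Suppose the statement holds for $k$, and let $B\in\cI_k$. Then $K1=\lc_kB=0$, so $K=\sum_xK(x)\pa_x$ by Lemma~\ref{l:basic}. If $x$ is one of the sites of $\pa^{(k)}$, then $\pa_x\pa^{(k)}=0$. Otherwise, with $\pi=\pi_{x,ke_1}$,
$$\pa_x\pa^{(k)}=\pi\pa^{(k+1)}\pi=\pi\pa^{(k+1)}+\pi\pa^{(k+1)}T_{x,ke_1}\;.$$
Substitution gives the statement for $k+1$.\qed

Two classes of operators will be used. The first one is $\cN=\cI_0\cap\cI_0^*$. The second one is the space $\cH$ of those $X\in\cI_0$ such that
$$X^z1=\alpha(z)+v(z)\,\eta_0+O(z^3)$$
for some real polynomials $\alpha$ and $v$, which then vanish at $0$. It contains $\cI_2$, $\pa^{(1)}$ and $\pa^{(2)}$.

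\begin{lem}\label{l:H}
If $X\in\cH$ and $B\in\cI_2$, then $[\bar X,B]\in\cI_2$. Moreover $\cI_0=\cH+\cN$, and bounded elements of $\cI_0$ have bounded components.
\end{lem}

\p Modulo $z^3$ we have
$$[X_x,B]^z1\equiv-B^z\big(\alpha(z)+v(z)\eta_x\big)\equiv-v(z)\,[B^z,\eta_x]1\;.$$
The sum over $x$ of the last expression is $-v(z)\frac d{dz}(B^z1)=O(z^3)$, which proves the first assertion.

For the second one, let $B\in\cI_{k-1}$ with $k=1$ or $2$, and let $f=\lc_kB$. Then
$$B-\mu(f)\,\pa^{(k)}-\Gamma_{f-\mu(f)}\,\pa^{(k)}\in\cI_k\;.$$
The second term is in $\cH$ and the third one in $\cN$. Apply this for $k=1$ and then for $k=2$.\qed

To produce symmetric elements of $\cH$ we need a symbol. Let $\mu^z$ be the Gibbs measure with chemical potential $\lambda+z$. The Taylor coefficients of $\mu^z(u)$ at $z=0$ extend continuously from local functions to $\cS$. To see this, let $u=B1$ with $B$ supported in $\Lambda_\ell$, and let $N_\ell$ be the number of particles in $\Lambda_\ell$. Then
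$$E_\ell(u^2)\leq\|BE_\ell\|^2\;,\quad
\mu^z(u)=\mu^z\left(\frac{E_\ell(u\,e^{zN_\ell})}{E_\ell(e^{zN_\ell})}\right)\;.$$
By Lemma~\ref{l:static}, each Taylor coefficient is $O(\ell^C\|BE_\ell\|)$. So it extends to a continuous functional on $\cA$ which vanishes on $\cI_0$.

The {\em symbol} of $B\in\cA$ is the formal series
$$s_B(y,z)=\mu^{y+z}(B^z1)\;.$$
For local $B$, the adjoint of $B^z$ in $L^2(\mu^{y+z})$ is $(B^*)^y$. Hence, by continuity,
\begin{equation}\label{e:symbol}
s_{B^*}(y,z)=s_B(z,y)\quad\mbox{for all}\quad B\in\cA\;.
\end{equation}

\begin{lem}\label{l:split}
If $s_W\equiv0$ modulo $y^3$ and $z^3$, then $W\in\cI_2+\cI_2^*$. The components are bounded if $W$ is bounded.
\end{lem}

\p We first show that, if $f\in\cS$ and $\mu^z(f)=O(z^3)$, then there is $F\in\cI_2^*$ with $F1=f$. Start with $F=\Gamma_f$. Suppose that $F1=f$ and $F^*\in\cI_{k-1}$, with $k=1$ or $2$, and let $u=\lc_kF^*$. By (\ref{e:symbol}),
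$$\mu^z\big((F^*)^z1\big)=\mu^z(f)=O(z^3)\;,$$
so $\mu(u)=0$. Replace $F^*$ by $F^*-\Gamma_u\pa^{(k)}\in\cI_k$. This does not change $F1$, because $\Gamma_u^*1=0$. After two steps we get the required $F$.

Now suppose that $W\in\cI_{k-1}$, with $0\leq k\leq2$, and let $f=\lc_kW$. The coefficient of $z^k$ in $s_W$ is $\kappa^k\mu^y(f)$. Thus $\mu^y(f)=O(y^3)$, and we can take $F$ as above. Then $F\pa^{(k)}\in\cI_2^*$, so its symbol is $O(y^3)$. Hence $W-F\pa^{(k)}$ belongs to $\cI_k$ and satisfies the same hypothesis as $W$. Apply this successively for $k=0,1,2$.\qed

\section{Estimates by leafwise derivatives}\label{sec:leafwise}

We now turn Lemma~\ref{l:structure} into inequalities. Let $\gamma(x,y)$ be the shortest lattice path from $x$ to $y$ which adjusts the coordinates in their natural order.

\begin{lem}\label{l:jump}
For all $x,y\in\Z^d$ and $u\in L^2(\mu)$,
$$\|T_{xy}u\|\leq C\sum_{b\in\gamma(x,y)}\|T_bu\|\;.$$
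\end{lem}

\p For paths of bounded length this follows by writing $\pi_{xy}$ as a product of exchanges along the path. Otherwise, choose points $x=x_0,x_1,\dots,x_n=y$ along $\gamma(x,y)$, separated by at least $dr$ and at most $2dr$ steps. Given the remaining variables, the $\eta_{x_i}$ are independent. Their parameters take a bounded number of values, and the ratios of their odds are bounded. Let $t(i,j)$ be the conditional $L^2$ norm of $T_{x_ix_j}u$. By Minkowski's inequality, it is enough to prove that
\begin{equation}\label{e:chain}
t(0,n)\leq C\sum_it(i,i+1)\;.
\end{equation}

Since $\pi_{x_ix_k}=\pi_{x_ix_j}\pi_{x_jx_k}\pi_{x_ix_j}$, we always have
$$t(i,k)\leq C\big(t(i,j)+t(j,k)\big)\;.$$
If the sites with indices $i_0<\dots<i_m$ have the same parameter, then the exchanges between them are unitary. Writing $\pi_{x_{i_0}x_{i_m}}$ as a product in which each consecutive exchange occurs at most twice, we get
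$$t(i_0,i_m)\leq2\sum_jt(i_j,i_{j+1})\;.$$

We prove (\ref{e:chain}) by induction on the number of values taken at the interior sites $x_1,\dots,x_{n-1}$. If there are none, then $n=1$. Otherwise let $i_0<\dots<i_m$ be all the interior indices where one fixed value is taken. The last two inequalities give
$$t(0,n)\leq C\Big(t(0,i_0)+\sum_jt(i_j,i_{j+1})+t(i_m,n)\Big)\;,$$
and the induction hypothesis applies to each term on the right.\qed

From $\pa_x=\pi_{xy}\pa_y\pi_{xy}$ and Lemma~\ref{l:jump} we obtain
\begin{equation}\label{e:move}
\|\pa_xu\|\leq C_0\|\pa_yu\|+C\|T_{xy}u\|\leq C_0\|\pa_yu\|+C\sum_{b\in\gamma(x,y)}\|T_bu\|\;.
\end{equation}
Write $\pa_S=\prod_{x\in S}\pa_x$. Let $S$ and $S'$ have the same cardinality, at most three, and be contained in $\Lambda_\ell$. Moving the points of $S\setminus S'$ one at a time, we get
\begin{equation}\label{e:move sets}
\|\pa_Su\|\leq C\|\pa_{S'}u\|+C\sum_{b\subset\Lambda_\ell}\|T_bu\|\;.
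\end{equation}
These inequalities also hold for $u=\bar f$ with $f\in\cS$, as is seen by taking limits of partial sums.

For $u\in\cS$ and $k=0,1,2$, set
$$\cE_k(u)=\sum_x\|\pa^{(k+1)}\tau_xu\|^2+\sum_b\|T_bu\|^2\;.$$

\begin{lem}\label{l:forms}
For $k=0,1,2$ and $u,v\in\cS$ we have the following:
\begin{itemize}
\item[$($i$)$] If $B\in\cI_k$, then $\sum_x\|B_xu\|^2\leq C|B|_m^2\,\cE_k(u)$, for some fixed $m$.
\item[$($ii$)$] If $M\in\cI_0\cap\cI_k^*$ is bounded, then $|\la v,\bar Mu\ra|\leq C\,\cE_k(v)^{1/2}\cE_0(u)^{1/2}$.
\item[$($iii$)$] $\cE_1(u)\leq\delta\,\cE_0(u)+C_\delta\,\cE_2(u)$ for each $\delta>0$.
\end{itemize}
\end{lem}

\p Property (i) follows from Lemmas~\ref{l:structure} and~\ref{l:jump}. For (ii), write $M=\sum_yK(y)\pa_y$ as in Lemma~\ref{l:basic}. Then $K(y)^*\in\cI_k$ and
$$\la v,\bar Mu\ra=\sum_{x,y}\la(K(y)^*)_xv,\pa_{x+y}u\ra\;,$$
so (i) applies.

For (iii), let $x_j=jre_1$, $1\leq j\leq n$. The $Q_{x_j}$ are commuting projections, and $k\leq1+k(k-1)$ for every integer $k$. Hence
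$$\sum_jQ_{x_j}\leq1+\sum_{i\neq j}Q_{x_i}Q_{x_j}\;.$$
Evaluating on $\pa_0u$, we get
$$\sum_j\|\pa_{x_j}\pa_0u\|^2\leq C\|\pa_0u\|^2+C\sum_{i\neq j}\|\pa_{x_i}\pa_{x_j}\pa_0u\|^2\;.$$
Apply (\ref{e:move sets}) on both sides and sum over all translates of $u$. The result is $n\,\cE_1(u)\leq C\cE_0(u)+C_n\cE_2(u)$, with $C$ independent of $n$.\qed

\section{The transverse operator}\label{sec:A}

In this section we construct the operator $A$ and prove the estimate which takes the place of a spectral gap.

\begin{prop}\label{p:A}
There is a bounded symmetric $X\in\cH$ such that
$$\la u,\bar Xu\ra\geq\cE_0(u)/C\quad\mbox{for all}\quad u\in\cS\;.$$
\end{prop}

\p Write $\rho(z)=\mu^z(\eta_0)$, and set
$$v(z)=z+v_2z^2\;,\quad v_2=-\frac{\rho''(0)}{2\chi}\;.$$
We first find a bounded local operator $X'$ with
\begin{equation}\label{e:jet}
X'^z1=v(z)\big(\eta_0-\rho(z)\big)+O(z^3)\;.
\end{equation}
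Let $1-P$ be the average over $\eta_0$ with respect to the Bernoulli measure. Then
$$P^z1=z(\eta_0-p)+z^2\big((p-\tfrac12)\eta_0-\tfrac p2\big)+O(z^3)\;.$$
By Lemma~\ref{l:static}, and since $\rho=p$ when $p$ is $0$ or $1$, the numbers $\rho-p$, $\chi$ and $v_2-(p-\frac12)$ are $O(\kappa^2)$. So the coefficients of $z$ and $z^2$ in the difference between the right hand side of (\ref{e:jet}) and $P^z1$ are uniformly $O(\kappa^2)$. Hence we can take $X'=P+f_1\pa^{(1)}+f_2\pa^{(2)}$, with bounded local functions $f_1$ and $f_2$.

Modulo $y^3$ and $z^3$, the symbol of $X'$ is $v(z)(\rho(y+z)-\rho(z))$. This is divisible by $yz$. Its coefficients of $y^2z$ and $yz^2$ are $\rho''(0)/2$ and $\rho''(0)+v_2\chi$, which are equal. By (\ref{e:symbol}) and Lemma~\ref{l:split}, the antisymmetric operator $X'-X'^*$ is in $\cI_2+\cI_2^*$. So it can be written as $B-B^*$ with $B\in\cI_2$. Then $X''=X'-B$ is bounded and symmetric, and it also satisfies (\ref{e:jet}).

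It remains to get positivity. Let $f=\kappa(\eta_0-\rho)/\chi$, which is bounded in $\cS$ because the operator $fE_{\{0\}}$ is bounded. Let $w=\lc_1\Gamma_f^*$. Since $\mu^z(f)=\kappa z+O(z^2)$, formula (\ref{e:symbol}) gives $\mu(w)=1$. The operator $a=\Gamma_f^*-\Gamma_{w-1}\pa_0$ satisfies
$$a-\pa_0\in\cI_1\;,\quad a^*1=f\;.$$
Therefore the symmetric operator $X''-\chi\kappa^{-2}a^*a$ is in $\cI_1$. By Lemma~\ref{l:forms},
\begin{align*}
\la u,\ov{X''}u\ra&\geq\chi\kappa^{-2}\sum_x\|a_xu\|^2-C\,\cE_1(u)^{1/2}\cE_0(u)^{1/2}\\
&\geq\cE_0(u)/C_1-C\,\cE_1(u)\\
&\geq\cE_0(u)/(2C_1)-C_2\,\cE_2(u)\;.
\end{align*}
Thus $X=X''+C_2\big(\pa^{(3)*}\pa^{(3)}+\sum_iT_i^*T_i\big)$ has the required properties, since the added term is in $\cI_2$.\qed

Define $A=1+\bar X$ on $\cS$. It is symmetric and $A\geq1$, so $\la u,A^ju\ra$ is nondecreasing in $j$. Commutation with $A$ preserves $\cI_0$ and $\cN$. By Lemma~\ref{l:H} it also preserves $\cI_2$.

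\begin{lem}\label{l:Sobolev}
For $u\in\cS$, $j\geq0$ and bounded $M\in\cN$,
\begin{gather}
\|A^j\bar Mu\|\leq C\|A^{j+2}u\|\;,\quad \tn A^j\bar Mu\tn\leq C\tn A^{j+2}u\tn\;,\label{e:order}\\
\sum_{x,y}\|\pa_x\pa_yu\|^2\leq C\|Au\|^2\;.\label{e:two}
\end{gather}
Moreover $\ov{M^*}$ is adjoint to $\bar M$ for both $\la\ ,\ \ra$ and $\lla\ ,\ \rra$, and $A\geq1$ for both.
\end{lem}

\p Put $\|u\|_A^2=\la u,Au\ra$. By Lemma~\ref{l:forms} and Proposition~\ref{p:A}, we have $|\la v,\bar Mu\ra|\leq C\|v\|_A\|u\|_A$. The same holds for $M'=[A,M]$. Hence
$$\|\bar Mu\|_A^2=\la\bar Mu,\bar MAu\ra+\la\bar Mu,\ov{M'}u\ra\leq C\|\bar Mu\|_A\,\|A^2u\|\;.$$
This gives the first inequality of (\ref{e:order}) for $j=0$. The general case follows by commuting $A^j$ with $\bar M$.

To pass to $\lla\ ,\ \rra$, let $u_\ell=|\Lambda_\ell|^{-1/2}\sum_{x\in\Lambda_\ell}\tau_x(u-\mu(u))$. The map $u\mapsto u_\ell$ commutes with $A$ and $\bar M$, and $\la u_\ell,v_\ell\ra\to\lla u,v\rra$ by Lemma~\ref{l:basic}. So all the assertions about $\lla\ ,\ \rra$ follow from those about $\la\ ,\ \ra$.

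For (\ref{e:two}), the pairs with $|x-y|_\infty<r$ contribute at most $C\cE_0(u)\leq C\|Au\|^2$. So it is enough to estimate the finite quantity $S=\sum_{x,y}\|Q_xQ_yu\|^2$. Distant projections commute, and thus
$$\Big\|\sum_yQ_yu\Big\|^2\leq S+C\cE_0(u)\;.$$
Since $[\bar X,Q_0]\in\cI_0$, Proposition~\ref{p:A} and Lemma~\ref{l:forms} yield
\begin{align*}
S&\leq C\sum_y\la Q_yu,\bar XQ_yu\ra
=C\sum_y\la Q_yu,\bar Xu\ra+C\sum_y\la Q_yu,[\bar X,Q_y]u\ra\\
&\leq C\big(S^{1/2}+\|Au\|\big)\|Au\|\;.\quad\Box
\end{align*}

The following inequality of Hardy type is the only place where $d\geq2$ is used.

\begin{prop}\label{p:Hardy}
For bounded $B\in\cI_2$ and each $\delta>0$, there is $C_\delta$ such that
$$\|B\bar f\|\leq\delta\,\|\nabla\ov{Af}\|+C_\delta\|\nabla\bar f\|\quad\mbox{for all}\quad f\in\cS\;.$$
\end{prop}

\p By translation invariance, $\|T_b\bar f\|\leq C\|\nabla\bar f\|$ for every bond $b$. So Lemmas~\ref{l:structure} and~\ref{l:jump} give
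\begin{equation}\label{e:H1}
\|B\bar f\|\leq C\|\pa^{(3)}\bar f\|+C\|\nabla\bar f\|\;.
\end{equation}
Let $W=\sum_i\|AT_i\bar f\|$. By translation invariance and (\ref{e:two}),
\begin{equation}\label{e:H2}
\sum_{b,y}\|\pa_0\pa_yT_b\bar f\|^2=\sum_i\sum_{x,y}\|\pa_x\pa_yT_i\bar f\|^2\leq CW^2\;.
\end{equation}

We keep one of the three flips at the origin, and send the other two alternately to infinity in opposite orthants. Fix an integer $m\geq\max(2,2C_0)$, with $C_0$ as in (\ref{e:move}). For $n\geq1$, let $x_n$ be independent random sites, with $(-1)^nx_n$ uniformly distributed in $[m^n,2m^n)^d$. Denote their law and expectation by ${\bf P}$ and ${\bf E}$, and set
$$a_n={\bf E}\,\|\pa_0\pa_{x_n}\pa_{x_{n+1}}\bar f\|\;.$$
The path $\gamma=\gamma(x_n,x_{n+2})$ is independent of $x_{n+1}$, and it meets neither $0$ nor $x_{n+1}$. So (\ref{e:move}), applied to $u=\pa_0\pa_{x_{n+1}}\bar f$, gives
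$$a_n\leq C_0a_{n+1}+C\sum_b{\bf P}(b\in\gamma)\,{\bf E}\,\|\pa_0\pa_{x_{n+1}}T_b\bar f\|\;.$$

The event $b\in\gamma$ fixes $d-1$ coordinates of the endpoints of $\gamma$, so its probability is at most $m^{-n(d-1)}$. The length of $\gamma$ is at most $2dm^{n+2}$. Since $d\geq2$, it follows that $\sum_b{\bf P}(b\in\gamma)^2\leq2dm^2$. Also $x_{n+1}$ takes each value with probability $m^{-(n+1)d}$. By the Cauchy-Schwarz inequality and (\ref{e:H2}),
$$a_n\leq C_0a_{n+1}+Cm^{-n}W\;.$$
On the other hand $a_n\leq Cm^{-nd}\|A\pa_0\bar f\|$ by (\ref{e:two}), so $C_0^na_n\to0$. Iterating, we get $a_n\leq Cm^{-n}W$ for all $n$.

By (\ref{e:move sets}) we have $\|\pa^{(3)}\bar f\|\leq Ca_n+C_n\|\nabla\bar f\|$. Taking $n$ large in (\ref{e:H1}), we obtain
\begin{equation}\label{e:H3}
\|B\bar f\|\leq\delta W+C_\delta\|\nabla\bar f\|\quad\mbox{for each}\quad\delta>0\;.
\end{equation}
Finally $AT_i\bar f=T_i\ov{Af}+[A,T_i]\bar f$, and $[A,T_i]\in\cI_2$. Applying (\ref{e:H3}) to these commutators with $\delta=1/(2d)$ gives $W\leq C\|\nabla\ov{Af}\|+C\|\nabla\bar f\|$. Inserting this in (\ref{e:H3}) completes the proof.\qed

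For $0<\e\leq1$ and $f,\phi\in\cS$, define
$$q(f,\phi)=\la\nabla\bar f,\nabla\bar\phi\ra+\e\lla f,\phi\rra\;,\quad
q_j(f)=\max_{0\leq i\leq j}q(A^if,A^if)^{1/2}\;.$$
If $B\in\cI_2$, then $A^jB=BA^j+\sum_{i<j}B^{(i)}A^i$ with $B^{(i)}\in\cI_2$. So Proposition~\ref{p:Hardy} gives, for bounded $B\in\cI_2$,
\begin{gather}
\|A^jB\bar f\|\leq Cq_{j+1}(f)\;,\quad\|A^j\nabla\bar f\|\leq Cq_j(f)\qquad(j\geq0)\;,\label{e:AB}\\
\|A^j\nabla\bar f-\nabla\ov{A^jf}\|\leq\delta q_j(f)+C_\delta q_{j-1}(f)\qquad(j\geq1)\;.\label{e:commute}
\end{gather}

\begin{prop}\label{p:apriori}
Let $B^1,\dots,B^n\in\cI_2$ be bounded. Suppose that $f,f',u_1,\dots,u_n\in\cS$ satisfy
$$q(f,\phi)=\sum_\alpha\la u_\alpha,B^\alpha\bar\phi\ra+\e\lla f',\phi\rra\quad\mbox{for all}\quad\phi\in\cS\;.$$
Then, for each $j\geq1$ and with a constant independent of $\e$,
$$q_j(f)\leq Cm_j\;,\quad\mbox{where}\quad m_j=\sum_\alpha\|A^{2j}u_\alpha\|+\sqrt\e\,\tn A^{2j}f'\tn\;.$$
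\end{prop}

\p Take $\phi=A^{2j}f$. On the right hand side, move all powers of $A$ to the left of $B^\alpha$. The operators which then act on $\bar f$ are in $\cI_2$. So, by (\ref{e:AB}), the right hand side is at most $Cm_jq_1(f)$.

On the left hand side we use, for each component of $\nabla$, an identity
$$\nabla A^{2j}=A^j\nabla A^j+\sum_{i\leq j}A^iB^{(i)}A^{j-1}\;,\quad B^{(i)}\in\cI_2\;,$$
which is obtained by repeated commutation. It gives
\begin{align*}
q(f,A^{2j}f)-q(A^jf,A^jf)={}&\la A^j\nabla\bar f-\nabla\ov{A^jf},\nabla\ov{A^jf}\ra\\
&+\sum_{i\leq j}\la A^i\nabla\bar f,B^{(i)}\ov{A^{j-1}f}\ra\;.
\end{align*}
By (\ref{e:AB}), (\ref{e:commute}) and Proposition~\ref{p:Hardy}, the absolute value of this difference is at most $Cq_j(f)\big(\delta q_j(f)+C_\delta q_{j-1}(f)\big)$. Choosing $\delta$ small, we conclude that
\begin{equation}\label{e:step}
q_j(f)\leq C\big(q_{j-1}(f)+m_j\big)\;.
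\end{equation}

It remains to estimate $q_0(f)$. Taking $\phi=f$, and using (\ref{e:step}) for $j=1$, we get
$$q_0(f)^2\leq Cm_1q_1(f)\leq Cm_1\big(q_0(f)+m_1\big)\;.$$
Thus $q_0(f)\leq Cm_1$, and the result follows from (\ref{e:step}) by induction.\qed

\begin{rem}\label{rem:d=1}
For $d=1$ the relative motion of three particles is recurrent, and the proof of Proposition~\ref{p:Hardy} fails. One cannot simply replace $\cI_2$ by $\cI_3$: At the next order, the symmetry of the symbol in Proposition~\ref{p:A} imposes two new conditions, while $v$ has only one new coefficient.
\end{rem}

\section{Variation of the Gibbs measure}\label{sec:transport}

Distinct Gibbs measures in $\cU$ are mutually singular. Here we identify their $L^2$ spaces, as formal power series in the parameter, in a way that is compatible with the ideal $\cI_2$.

To have uniform bounds near $p=0$ and $p=1$, we use the coordinate $\theta\in[0,\pi/2]$ given by $p=\sin^2\theta$. Let $t\mapsto(\beta_t,\theta_t)$ be a line of unit speed which passes through the fixed point at $t=0$. A subscript $t$ refers to the corresponding parameters. Smooth functions of $t$ are identified with their Taylor series at $0$, and $Y^{[j]}$ is the coefficient of $t^j$ in a series $Y_t$.

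The {\em flow} with generator $Y_t\in\cI_0[[t]]$ is the formal series of operators on $\cS$ defined by
$$F_0=1\;,\quad F_t'=\bar Y_tF_t\;.$$
It commutes with translations and fixes the function $1$. The coefficients of $t^j$ in $F_t$ and $F_t^{-1}$ are polynomials in the operators $\ov{Y^{[i]}}$ with $i<j$. For $B\in\cA$, the series $B_t=F_tBF_t^{-1}$ satisfies $B_t'=[\bar Y_t,B_t]$, so its coefficients are in $\cA$. They are in $\cI_0$ if $B\in\cI_0$, and in this case
$$F_t(B\bar f)=B_t\,\ov{F_tf}\;.$$
By Lemma~\ref{l:H}, they are in $\cI_2$ if $B\in\cI_2$ and $Y_t\in\cH[[t]]$.

\begin{prop}\label{p:transport}
Let $g$ be as in Theorem~\ref{t:general}. There are flows $\Theta_t$ and $V_t$ with the following properties:
\begin{itemize}
\item[$($i$)$] The generator of $V_t$ has bounded coefficients, which belong to $\cN$.
\item[$($ii$)$] For $u,v\in\cB$,
$$\mu_t(uv)=\la V_t^{-1}\Theta_tu,V_t^{-1}\Theta_tv\ra\;,\quad
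\lla u,v\rra_t=\lla V_t^{-1}\Theta_tu,V_t^{-1}\Theta_tv\rra\;.$$
\item[$($iii$)$] The components of $\Theta_t\nabla_t\Theta_t^{-1}$ have bounded coefficients in $\cI_2$, and those of $\Theta_tg_t$ have bounded coefficients in $\cS$.
\end{itemize}
\end{prop}

\p We shall take $\Theta_t=V_tR_tO_t$. The factor $O_t$ transports the a priori measure, $R_t$ transports the interaction, and $V_t$ restores the ideal $\cI_2$.

{\em Construction of $O_t$}. For a function $u$ on $\{0,1\}$, let
$$\iota_tu=\big(u(0)\cos\theta_t,\ u(1)\sin\theta_t\big)\in\R^2\;.$$
This is an isometry for the Bernoulli measure of density $p_t$. Let $J$ be the rotation of $\R^2$ by $\pi/2$, and set $o_t=\iota_0^{-1}e^{(\theta_0-\theta_t)J}\iota_t$. Then $o_t1=1$, and
$$y_t:=o_t^{-1}o_t'=j_t+\tfrac12\lambda'(\eta_0-p_t)\;,\quad\mbox{where}\quad j_t=-\theta'\,\iota_t^{-1}J\iota_t\;.$$
Let $O_t$ be the tensor product of copies of $o_t$ over all sites. It acts on local functions and commutes with the exchanges, and its Taylor series is a flow. The operator $O_tj_tO_t^{-1}=j_0$ is bounded, and the operators $O_t\eta_xO_t^{-1}$ have bounded Taylor coefficients. Hence so does $O_tu_tO_t^{-1}$ for each local function $u_t$ with fixed support and bounded derivatives in $t$.

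For local $u$ and $v$, let $\omega_t(u,v)=\mu_t(O_t^{-1}u\cdot O_t^{-1}v)$. By (\ref{e:response}),
\begin{equation}\label{e:omega}
\omega_t'(u,v)=\sum_x\omega_t\big(u,(Z_t)_xv\big)\;,
\end{equation}
where $O_t^{-1}Z_tO_t$ is obtained by subtracting from $\lambda'\eta_0-h'$ its mean, the operator $y_t$, and the adjoint of $y_t$ in $L^2(\mu_t)$. The terms containing $\lambda'\eta_0$ cancel, so
$$Z_t=O_t\big(-h'-j_t+e^{H_t}j_te^{-H_t}\big)O_t^{-1}+\zeta_t$$
with $\zeta_t$ scalar. Only the terms of $H_t$ which contain $\eta_0$ occur here. Thus $Z_t-\zeta_t$ is local and has bounded coefficients. Moreover $Z_t$ is symmetric for $\omega_t$, and $\omega_t(1,Z_t1)=0$.

{\em Construction of $R_t$}. We look for a flow $R_t$, with generator $Y_t$, such that
\begin{equation}\label{e:isometry}
\omega_t(u,v)=\la R_tu,R_tv\ra\quad\mbox{for local $u$ and $v$.}
\end{equation}
Put $\widetilde Z_t=R_tZ_tR_t^{-1}$. Suppose that bounded operators $Y^{[i]}\in\cI_0$ have been chosen for $i<j$, in such a way that $Y^{[i]}+Y^{[i]*}=\widetilde Z^{[i]}$ and (\ref{e:isometry}) holds modulo $t^{j+1}$. This is true for $j=0$.

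The coefficient $Z=\widetilde Z^{[j]}$ is then determined. By (\ref{e:isometry}) modulo $t^{j+1}$ and the properties of $Z_t$, it is symmetric and $\mu(Z1)=0$. Since $Z-\zeta^{[j]}$ is bounded, the last equality shows that $\zeta^{[j]}$ is bounded, and hence so is $Z$. Define
$$Y^{[j]}=\tfrac12\big(Z-\Gamma_{Z1}+\Gamma_{Z1}^*\big)\in\cI_0\;.$$
Then $Y^{[j]}+Y^{[j]*}=Z$. Modulo $t^{j+1}$, and using (\ref{e:omega}), we get
\begin{align*}
\frac d{dt}\la R_tu,R_tv\ra&=\sum_x\la R_tu,(Y_t+Y_t^*)_xR_tv\ra\\
&\equiv\sum_x\la R_tu,R_t(Z_t)_xv\ra\equiv\omega_t'(u,v)\;.
\end{align*}
So (\ref{e:isometry}) holds modulo $t^{j+2}$, and the induction proceeds.

{\em Construction of $V_t$}. If $V_t$ has generator $M_t$, then $V_tR_t$ has generator $M_t+V_tY_tV_t^{-1}$. The coefficient of $t^j$ in $V_tY_tV_t^{-1}$ is in $\cI_0$, and it involves only the $M^{[i]}$ with $i<j$. By Lemma~\ref{l:H}, we can successively choose bounded $M^{[j]}\in\cN$ so that the generator of $V_tR_t$ has bounded coefficients in $\cH$. This gives (i).

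We have $O_t\nabla_{i,t}O_t^{-1}=O_t(c_{i,t}/2)^{1/2}O_t^{-1}\,T_i$ and $O_tg_t=(O_tg_tO_t^{-1})1$. These series have bounded coefficients in $\cI_2$ and $\cS$, respectively, and (iii) follows.

The first equality of (ii) is (\ref{e:isometry}) for local functions, and it extends to $\cB$ by continuity. Apply it to the pairs $(u,\tau_xv)$, $(u,1)$ and $(v,1)$, and sum the covariances over $x$. By Lemmas~\ref{l:static} and~\ref{l:basic}, this gives the second equality.\qed

\section{Proof of the general result}\label{sec:general}

We can now prove Theorem~\ref{t:general}. Recall that the dynamics has finite speed of propagation \cite[Chapter~I]{Li}: If $u$ depends only on the variables in $\Lambda_\ell$, then $e^{sL}u$ is within uniform distance $C\ell^de^{Cs-\ell/C}\|u\|_\infty$ of a function of the variables in $\Lambda_{2\ell}$. Also $e^{sL}$ is a contraction for the uniform norm. Hence, for fixed $\e>0$, the operator
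$$(\e-L)^{-1}=\int_0^\infty e^{-\e s}e^{sL}\,ds$$
is continuous on $\cB$, uniformly in $\beta$. By the resolvent identity it depends smoothly on $\beta$.

We have $L=-\sum_i\ov{\nabla_i^*\nabla_i}$, and the local operators $\nabla_i^*$ do not depend on $p$. Define
$$\psi=-(\e-L)^{-1}\sum_i\nabla_i^*g_i\in\cB\;,\quad w=g+\nabla\bar\psi\;.$$
For $\phi\in\cB$, translation invariance gives $\lla-L\psi,\phi\rra=\la\nabla\bar\psi,\nabla\bar\phi\ra$ and $\sum_i\lla\nabla_i^*g_i,\phi\rra=\la g,\nabla\bar\phi\ra$. Therefore
\begin{equation}\label{e:EL}
\la w,\nabla\bar\phi\ra+\e\lla\psi,\phi\rra=0\quad\mbox{for all}\quad\phi\in\cB\;.
\end{equation}
It follows that
$$\sigma_\e:=\|w\|^2+\e\tn\psi\tn^2=\inf_{f\ \rm local}\big(\|g+\nabla\bar f\|^2+\e\tn f\tn^2\big)\;.$$
So $\sigma_\e$ decreases to $\sigma:=\|\Pi g\|^2$ as $\e\to0$. Moreover $w\to\Pi g$, because
$$\|w-\Pi g\|^2=\|w\|^2-\sigma\leq\sigma_\e-\sigma\;.$$
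By Lemma~\ref{l:static}, each $\sigma_\e$ is a smooth function of $(\beta,p)$.\medskip

{\em Proof of property~$($i$)$}. By continuity, (\ref{e:EL}) says that $q(\psi,\phi)=-\la g,\nabla\bar\phi\ra$ for all $\phi\in\cS$. By Proposition~\ref{p:apriori} and (\ref{e:AB}), all the norms $\|A^jw\|$ are bounded independently of $\e$. Since $Q_0\in\cN$, the same holds for $\|(\sum_xQ_x)^jw\|$ by (\ref{e:order}). The powers of the selfadjoint heat bath generator have weakly closed graphs, so the result follows by letting $\e\to0$.\qed

{\em Proof of property~$($ii$)$}. Take a line of parameters as in Section~\ref{sec:transport}, and set
$$f_t=\Theta_t\psi_t\;,\quad\widetilde\nabla_t=\Theta_t\nabla_t\Theta_t^{-1}\;,\quad
\widetilde w_t=\Theta_tw_t=\Theta_tg_t+\widetilde\nabla_t\bar f_t\;.$$
Let $K_t=(V_t^{-1})^*V_t^{-1}$. By Lemma~\ref{l:Sobolev}, the adjoint is the same for both scalar products. We have $K^{[0]}=1$, and the other coefficients of $K_t$ are polynomials in operators $\bar M$ with bounded $M\in\cN$.

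By Proposition~\ref{p:transport}, equation (\ref{e:EL}) becomes
\begin{equation}\label{e:ELt}
\la K_t\widetilde w_t,\widetilde\nabla_t\bar\phi\ra+\e\lla K_tf_t,\phi\rra=0
\end{equation}
for $\phi\in\Theta_t\cB$. The coefficients of $\Theta_t$ are continuous on $\cS$, the space $\cB$ is dense in $\cS$, and $\Theta_t$ is invertible on $\cS[[t]]$. So (\ref{e:ELt}) holds for all $\phi\in\cS$.

We claim that, for all $j$ and $k$,
\begin{equation}\label{e:claim}
q_k(f^{[j]})\leq C_{j,k}\;.
\end{equation}
Suppose this is known for the coefficients of order less than $j$. The coefficient of $t^j$ in (\ref{e:ELt}) is an equation
$$q(f^{[j]},\phi)=\sum_\alpha\la u_\alpha,B^\alpha\bar\phi\ra+\e\lla f',\phi\rra\;.$$
Here the $B^\alpha$ are components of coefficients of $\widetilde\nabla_t$, so they are bounded elements of $\cI_2$, and $f'=-\sum_{i<j}K^{[j-i]}f^{[i]}$. Each $u_\alpha$ is obtained by applying a coefficient of $-K_t$ either to a bounded element of $\cS$, or to a function $B\ov{f^{[i]}}$ with $i<j$ and bounded $B\in\cI_2$. By (\ref{e:order}), (\ref{e:AB}) and the induction hypothesis, all the quantities $\|A^ku_\alpha\|$ and $\sqrt\e\,\tn A^kf'\tn$ are bounded. Then Proposition~\ref{p:apriori} gives (\ref{e:claim}).

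By Proposition~\ref{p:transport}, the Taylor series of $\sigma_\e$ along the line is
$$\la K_t\widetilde w_t,\widetilde w_t\ra+\e\lla K_tf_t,f_t\rra\;.$$
Its coefficients are bounded by (\ref{e:order}), (\ref{e:AB}) and (\ref{e:claim}). The bounds do not depend on $\e$, on the direction of the line, or on the base point. By polarization, each partial derivative of $\sigma_\e$ with respect to $(\beta,\theta)$ is uniformly bounded on the part of our box where $0<p<1$, and thus on the whole box by continuity. By the Arzel\`a-Ascoli theorem, $\sigma$ is a smooth function of $(\beta,\theta)$, and $\sigma_\e\to\sigma$ with all derivatives.

This proves (ii) for $0<p<1$. Since $\sigma_\e$ is a smooth function of $(\beta,\sin^2\theta)$, all its derivatives of odd order in $\theta$ vanish at $\theta=0$. So do those of $\sigma$, and the even extension of $\sigma$ across $\theta=0$ is smooth. A smooth function which is even in $\theta$ is a smooth function of $\theta^2$ and the remaining variables \cite{Wh}. Hence $\sigma$ is smooth in $(\beta,p)$ up to $p=0$. The argument at $\theta=\pi/2$ is the same.\qed

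\section{Application to the diffusion matrix}\label{sec:D}

It remains to deduce Theorem~\ref{t:D} and its corollaries.\medskip

{\em Proof of Theorem~\ref{t:D}}. By Lemma~\ref{l:static}, $\rho$ is smooth on $\cU$ and $\pa_p\rho>0$. So $(\beta,\rho)$ are local coordinates. By Theorem~\ref{t:general}, $\|\Pi g^\xi\|^2$ is smooth on $\cU$. It vanishes at $p=0$ and $p=1$, where $g^\xi=0$ almost surely. Hence its quotient by $p(1-p)$ is smooth. By (\ref{e:D}),
$$\xi\cdot D\xi=\frac{\|\Pi g^\xi\|^2}{p(1-p)\,\pa_p\rho}$$
is smooth for every $\xi\in\R^d$, and the result follows by polarization.\qed

{\em Proof of Corollary~\ref{c:dilute}}. The conditional law of $\eta_0$ depends on finitely many other variables, and it varies with them by at most $Cp(1-p)$. So Dobrushin's condition holds uniformly when $p$ is close to $0$ or to $1$. These points are therefore mixing, and Theorem~\ref{t:D} applies.\qed

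{\em Proof of Corollary~\ref{c:Ising}}. The Ising model on $\Z^2$ satisfies the strong mixing condition for large squares whenever the temperature is above the critical one, or the magnetic field is not zero \cite{MOS}, \cite{SS}. This condition is stable under small changes of the interaction \cite{Ma}. So every point outside the closed coexistence line is mixing, and Theorem~\ref{t:D} applies.\qed

\end{document}
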